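\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{lewkotheorem}{Theorem (Lewko)}
\newtheorem*{guvtheorem}{Theorem (Guruswami--Umans--Vadhan)}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\PGL}{\operatorname{PGL}_2}
\newcommand{\card}[1]{\lvert #1\rvert}
\newcommand{\one}{\mathbf 1}
\title[M\"obius expansion and two-source extractors]{M\"obius expansion and two-source extractors with negligible error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $X$ and $Y$ be independent random $n$-bit strings, each of
min-entropy at least $k$. We construct a deterministic polynomial-time
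function that extracts $1.99k$ bits from $(X,Y)$ with error
\[
 2^{-\Omega(k^{64}/n^{63})},
\]
provided that $k^{64}/n^{63}\ge C\log n$. The error is therefore
exponentially small at every positive entropy rate, where the best
previous construction required rate greater than $1/3$. It remains
negligible for $k=n^{0.99}$. The proof uses a bound for rich M\"obius
transformations and an additive energy estimate on a moment curve.
\end{abstract}
\maketitle

\section{Introduction}
A long-standing problem in pseudorandomness is to obtain almost perfect
random bits from two independent weak sources. A random string in
$\bits^n$ is a \emph{$k$-source} if it takes no value with probability
above $2^{-k}$, and $k/n$ is its \emph{rate}. A function
\[
 \Ext:\bits^n\times\bits^n\to\bits^r
\]
is a \emph{two-source extractor} for entropy $k$ with error
$\varepsilon$ if $\Ext(X,Y)$ is within statistical distance
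$\varepsilon$ of uniform for all independent $k$-sources $X,Y$.
Cryptographic applications need an error that is \emph{negligible},
that is, $n^{-\omega(1)}$.

Chor and Goldreich \cite{CG} obtained exponentially small error at
every rate above $1/2$. They showed that the Paley graph conjecture
would give it at every positive rate. Bourgain \cite{Bourgain} reached
a rate slightly below $1/2$, and Lewko \cite{Lewko} recently reached
every rate above $1/3$. It has remained open to construct a
polynomial-time extractor with negligible error at every constant
rate; see \cite{BCDLT}.

We solve this problem, and allow the rate to be polynomially small.
Logarithms are to base $2$, and $n\ge2$ throughout.

\begin{theorem}\label{thm:main}
For every $\eta\in(0,1)$ there is $c>0$ with the following property.
Let $k\le n$ be positive integers such that
\begin{equation}\label{eq:main}
 \ell:=\lfloor ck^{64}/n^{63}\rfloor\ge\log n.
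\end{equation}
Then there is a two-source extractor for entropy $k$, computable in
deterministic time polynomial in $n$, with at least $(2-\eta)k$ output
bits and error at most $2^{-\ell}$. In particular, the error is
\begin{enumerate}
\item[(i)] $2^{-\Omega(n)}$ if $k\ge\delta n$ for any fixed $\delta>0$;
\item[(ii)] $2^{-\Omega(n^{0.36})}$ if $k\ge n^{0.99}$.
\end{enumerate}
\end{theorem}

Part (i) lowers the threshold $1/3$ of \cite{Lewko} to $0$. To our
knowledge, part (ii) is the first construction with negligible error
when both sources have sublinear entropy. Raz \cite{Raz} allows one
source to have very low entropy, but the other must have rate above
$1/2$. Chattopadhyay and Zuckerman \cite{CZ} reach polylogarithmic
entropy with polynomially small error, and Li \cite{Li23} reaches
logarithmic entropy with constant error. For small error and low
entropy, \cite{BCDLT} gives a conditional construction, and
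\cite{BCDT} gives a condenser, whose output has high entropy but need
not be close to uniform. We have not optimised the exponent $64$. Our
method does not reach polylogarithmic entropy.

Our starting point is Zhi's estimate for rich M\"obius transformations
\cite[Lemma~2.1]{Zhi}. It is proved by fixing an incident pair, as in
Warren and Wheeler \cite{WW}, and applying the incidence theorem of
Lewko \cite{Lewko}; see also Miao and Xie \cite{MX}. The idea of
iterating an expansion estimate to raise the rate of a source is due
to Barak, Kindler, Shaltiel, Sudakov and Wigderson \cite{BKSSW}, Raz
\cite{Raz} and Zuckerman \cite{Zuckerman}. Their condensers could also
serve at this stage.

Section~3 is a self-contained variant of known techniques: alternating
extraction \cite{DP}, Rao's merging of rows \cite{Rao}, and Cohen's
flip-flop \cite{Cohen}. Passing to sums of independent copies by
H\"older's inequality comes from \cite{Bourgain}, and BCH encodings
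were combined with inner products in \cite{Li12}. We lengthen the
output by Shaltiel's method \cite{Shaltiel}. The new step is
Proposition~\ref{prop:extract}, which justifies the use of many
correlated seeds computed from both sources.

Here is the idea of the proof. M\"obius expansion gives maps
$F_1,\dots,F_t$ such that some $F_i(X)$ and some $F_j(Y)$ have rate
about $3/4$. Let $Z(x,y)$ list a few bits of every field product
$F_i(x)F_j(y)$. One entry of this list is a good seed, although we do
not know which. From any \emph{fixed} list $z$ containing a good seed,
a short protocol produces almost uniform elements $\tilde x,\tilde y$
of a field of characteristic two. We put
\[
 G_z(x,y)=\sum_{j=1}^K(\tilde x\tilde y)^{2j-1}
\]
and output some bits of $G_{Z(x,y)}(x,y)$.

The difficulty is that conditioning on $Z=z$ destroys the independence
of the sources. We instead expand $\one_{Z=z}$ into bilinear phases in
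the vectors $(F_i(x))_i$ and $(F_j(y))_j$. Sums of $K$ such vectors
stay in a group whose size does not depend on $K$. Sums of $K$ points
of the curve $(\xi,\xi^3,\dots,\xi^{2K-1})$ have almost minimal
energy. For suitable $K$, this makes $G_z$ so weakly correlated with
each phase that we can sum over all $z$.

Section~2 constructs the maps $F_i$, and Section~3 describes the
protocol. Section~4 proves the correlation estimate and deduces
Theorem~\ref{thm:main}.

\section{Rich M\"obius transformations and expanding families}
The incidence theorem we need is contained in
\cite[Theorem~1]{Lewko}.

\begin{lewkotheorem}
Let $p$ be prime. The number of incidences between a set $P$ of points
and a set $\mathcal L$ of lines in $\F_p^2$ is at most
\begin{equation}\label{eq:ST}
 3(\card P\card{\mathcal L})^{2/3}+\card P+\card{\mathcal L}
 +2\card P\card{\mathcal L}/p.
\end{equation}
\end{lewkotheorem}

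Define $\varphi:\F_p^7\to\F_p$ at $(x_1,x_2,x_3,x_4,y_1,y_2,y_3)$ as
follows. Suppose that the $x_i$ are distinct, that the $y_i$ are
distinct, and that the unique $g\in\PGL(\F_p)$ with $g(x_i)=y_i$ for
$i\le3$ has $g(x_4)\ne\infty$. Then the value of $\varphi$ is
$g(x_4)$. In all other cases we call the tuple degenerate and give it
the value $0$.

\begin{lemma}\label{lem:rich}
If $S\subset\F_p$ has $M\ge1$ elements, then
\begin{equation}\label{eq:cross}
 \card{\{z\in S^7:\varphi(z)\in S\}}\ll M^6\log(2M)+M^8/p.
\end{equation}
\end{lemma}
\begin{proof}
Write $i(g)=\card{\{x\in S:g(x)\in S\}}$ and $\kappa_0=4+4M^2/p$. We
first recall the proof of Zhi's bound
\begin{equation}\label{eq:tail}
 \card{\{g:i(g)\ge\kappa\}}\ll M^6/\kappa^4
 \qquad(\kappa_0\le\kappa\le M).
\end{equation}
Suppose that $h$ of these maps send $a$ to $b$, where $a,b\in S$. In
the coordinates $1/(x-a)$ and $1/(y-b)$ their graphs are distinct
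lines. Each contains at least $\kappa-1$ points of a fixed set of size
at most $M^2$. By \eqref{eq:ST},
$\kappa h/2\le3M^{4/3}h^{2/3}+M^2$, and so $h\ll M^4/\kappa^3$. There
are $M^2$ pairs $(a,b)$, and each map is counted at least $\kappa$
times. This gives \eqref{eq:tail}.

At most $10M^6$ tuples in $S^7$ are degenerate. The number of other
tuples counted in \eqref{eq:cross} is
\[
 \sum_g i(g)(i(g)-1)(i(g)-2)(i(g)-3).
\]
Three incident pairs determine $g$, so
$\sum_gi(g)(i(g)-1)(i(g)-2)\le M^6$. The maps with $i(g)<\kappa_0$
therefore contribute at most $\kappa_0M^6$. By \eqref{eq:tail}, each
dyadic range of $i(g)$ between $\kappa_0$ and $M$ contributes
$O(M^6)$.
\end{proof}

Call a family of maps $F_1,\dots,F_t:\bits^n\to\bits^m$
\emph{$k$-expanding} if every $\mathcal X\subset\bits^n$ with
$\card{\mathcal X}>2^{k/2}$ satisfies
$\card{F_i(\mathcal X)}>2^{3m/4}$ for some $i$.

\begin{lemma}\label{lem:family}
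Let $k\le n$, with $k^{64}/n^{63}$ larger than a suitable absolute
constant. There is a $k$-expanding family in which $t$ is a power of
two and
\begin{equation}\label{eq:family}
 t^4\ll(n/k)^{63},\qquad k/(16t)\le m\le k.
\end{equation}
The family is computable in polynomial time from any primes
$p_i\in(2^{m_i},2^{m_i+1})$, $0\le i<e$. Here the positive integers
$e$ and $m_i$ depend only on $n$ and $k$, and $\sum_{i<e}m_i\le k/48$.
\end{lemma}
\begin{proof}
Put $\alpha=k/(4n)$ and $\beta_0=3/4$. Let
$\beta_{i+1}=\beta_i-1/40$ for $i<10$, so that $\beta_{10}=1/2$, and
let $\beta_{i+1}=13\beta_i/15$ for $i\ge10$. Let $e$ be the first
index with $\beta_e\le\alpha$. Since $\log8/\log(15/13)<14.6$, we have
$8^e\ll(n/k)^{14.6}$. Direct calculation gives
\begin{equation}\label{eq:margin}
 7\beta_{i+1}\ge\max\{6\beta_i,8\beta_i-1\}+\alpha/15\qquad(i<e).
\end{equation}
Put $m=\lfloor k/(8\cdot7^e)\rfloor$ and $m_i=7^im$ for $0\le i\le e$.
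By hypothesis $m\alpha^2$ exceeds a large constant. In particular
$k/16\le m_e\le k/8$ and $\sum_{i<e}m_i\le k/48$.

Read a string of length $m_{i+1}$ as seven integers in $[0,2^{m_i})$,
and hence as a point $z\in\F_{p_i}^7$. Its seven coordinates and the
last $m_i$ binary digits of $\varphi(z)$ define eight maps to
$\bits^{m_i}$. Suppose that all eight images of a set $\mathcal X$
have size at most $2^{\beta_im_i}$. Then the coordinates and
$\varphi$-values of its elements lie in a set of size at most
$9\cdot2^{\beta_im_i}$. Lemma~\ref{lem:rich} and \eqref{eq:margin}
give
\[
 \card{\mathcal X}\le O(m_i)\,2^{\max\{6\beta_i,8\beta_i-1\}m_i}
 \le2^{\beta_{i+1}m_{i+1}}.
\]
By composition we obtain $8^e$ maps $\bits^{m_e}\to\bits^m$. Every set
of more than $2^{\alpha m_e}$ strings has an image of size greater
than $2^{3m/4}$ under one of them.

Let $t_0$ be the least power of two with $t_0m_e\ge n$, so that
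$t_0m_e<2n$. Pad an $n$-bit string with zeros, cut it into $t_0$
blocks of length $m_e$, and apply the $8^e$ maps to each block. A set
of more than $2^{k/2}$ strings takes more than
$2^{k/(2t_0)}\ge2^{\alpha m_e}$ values on some block, so this family
is $k$-expanding. Its size is $t=t_08^e\ll(n/k)^{15.6}$, and
\eqref{eq:family} follows.
\end{proof}

\section{Merging candidate seeds}
Let $U$ denote a uniform string of the appropriate length, independent
of all other variables. A map $H:\bits^n\times\bits^d\to\bits^r$ is a
\emph{strong seeded extractor} for entropy $k$ with error
$\varepsilon$ if $(U,H(X,U))$ is within $\varepsilon$ of uniform for
every $k$-source $X$. One may shorten the output or add unused seed
bits. We use the construction of \cite{GUV} in its standard strong
form.

\begin{guvtheorem}
For every $\eta\in(0,1)$ there is an integer $C(\eta)\ge1$ such that,
whenever $0<\varepsilon\le1/2$ and
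$C(\eta)\log(n/\varepsilon)\le k\le n$, there is a polynomial-time
strong seeded extractor for entropy $k$ with error $\varepsilon$,
seed length at most $C(\eta)\log(n/\varepsilon)$, and output length at
least $(1-\eta)k$.
\end{guvtheorem}

Put $C_0=C(1/2)$. We consider deterministic protocols in which Alice
holds $X$, Bob holds $Y$, and they announce strings of prescribed
lengths. If $\Pi$ is the transcript, then each event $\Pi=\pi$ is a
product set. Independent inputs therefore remain independent given
$\Pi$.

Say that a random string $A$ is \emph{$(g,\varepsilon)$-uniform given
$W$} if
\[
 \EE\,b(W,A)\le2^g\,\EE\,b(W,U)+\varepsilon
\]
for every function $b$ with values in $[0,1]$. For $g=0$ this says
that $(W,A)$ is within $\varepsilon$ of $(W,U)$, and we then write
\emph{$\varepsilon$-uniform}.

\begin{lemma}\label{lem:step}
Let $X,Y$ be independent $k$-sources and let $\Pi$ be a transcript.
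Let $A$ and $\Lambda$ be functions of $(X,\Pi)$, where $\Lambda$ has
$j$ bits, and let $\Lambda'$ be a function of $(Y,\Pi,\Lambda)$.
Suppose that $(\Pi,\Lambda,\Lambda')$ has at most $k/4$ bits and that
$A$ is $(g,\varepsilon)$-uniform given $\Pi$. If $H$ is a strong
seeded extractor for entropy $k/2$ with error $\varepsilon_0$, then
$H(Y,A)$ is $\varepsilon'$-uniform given $(X,\Pi,\Lambda')$, where
\[
 \varepsilon'=\varepsilon+2^{g+j}\varepsilon_0+2^{-k/4}.
\]
\end{lemma}
\begin{proof}
For each value $(\pi,l)$ of $(\Pi,\Lambda)$, partition Bob's side of
the event $\Pi=\pi$ according to the resulting value of $\Lambda'$.
Call a part small if $Y$ lies in it with probability less than
$2^{-k/2}$. There are at most $2^{k/4}$ parts altogether, so the part
that actually occurs is small with probability at most $2^{-k/4}$.
Conditioned on any other part, $Y$ is a $(k/2)$-source.

For a seed $\sigma$, consider the distance from uniform of
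$H(Y,\sigma)$ conditioned on a part, and replace it by $0$ if the part
is small. Let $b_l(\pi,\sigma)$ be the average of this quantity over
the parts, with respect to the law of $Y$ given $\Pi=\pi$. Put
$b_l(\pi,\cdot)=0$ if $(\pi,l)$ does not occur. Then $0\le b_l\le1$
and $\EE\,b_l(\pi,U)\le\varepsilon_0$. Since $X$ and $Y$ are
independent given $\Pi$, the distance to be estimated is at most
$2^{-k/4}+\EE\,b_\Lambda(\Pi,A)$. Now apply the hypothesis on $A$ to
$b=\max_lb_l$, which satisfies $\EE\,b(\Pi,U)\le2^j\varepsilon_0$.
\end{proof}

\begin{lemma}\label{lem:merge}
Let $s$ be a power of two and let $\lambda\ge\log n$ be an integer.
Put
\[
 u=2C_0\lambda,\qquad v=C_0(2\lambda+u),
\]
and suppose that $40sv\le k\le n$. There is a polynomial-time protocol
in which Alice starts with $x\in\bits^n$ and
$A_1,\dots,A_s\in\bits^v$, Bob starts with $y\in\bits^n$, and they
finish with strings $\tilde x$ and $\tilde y$, respectively, of length
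$\lfloor k/8\rfloor$. It has the following property.

Suppose that the inputs are independent $k$-sources $X,Y$, that the
$A_i$ are functions of $X$, and that some $A_a$ is a
$(v-2\lambda)$-source. Then each of $\tilde x,\tilde y$ is
$20s2^{-\lambda}$-uniform given the transcript.
\end{lemma}
\begin{proof}
We use two strong seeded extractors for entropy $k/2$, both denoted by
$H$. One has seed length $u$ and error $2^{-\lambda}$. The other has
seed length $v$ and error $2^{-\lambda-u}$. Their outputs may be given
any length up to $k/4$.

Each round halves the number of strings. Suppose that Alice holds the
current strings. She groups them into pairs, and the following steps
are performed on all pairs $(A_1,A_2)$ in parallel.
\begin{enumerate}
\item Alice announces $A_1,A_2$. Bob computes $B_1=H(y,A_1)$ of length
$v$ and $B_2=H(y,A_2)$ of length $u$.
\item Bob announces $B_1,B_2$. Alice computes $D_1=H(x,B_1)$ of length
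$u$ and $D_2=H(x,B_2)$ of length $v$.
\item Alice announces $D_1,D_2$. Bob computes
$A'=H(y,D_1)\oplus H(y,D_2)$ of length $v$.
\end{enumerate}
The next round uses the strings $A'$, with the roles reversed.
Eventually one string $A$ remains, held, say, by Alice. She announces
it. Bob computes $(B,\tilde y)=H(y,A)$, where $B$ has length $v$, and
announces $B$. Alice computes $\tilde x=H(x,B)$.

The transcript has at most $8sv$ bits. The auxiliary strings
$\Lambda,\Lambda'$ below have at most $2v$ bits in total, so the
length condition of Lemma~\ref{lem:step} always holds. We shall apply
that lemma with $g+j\le u$ for seeds of length $v$, and with $g=j=0$
for seeds of length $u$. Each application then adds at most
$2^{1-\lambda}$ to the error. The strings $\Lambda,\Lambda'$ are empty
unless specified.

Let $\Pi_0$ be the transcript before a round, and let $\Pi_i$ be the
transcript after step $i$. Suppose that one member of a pair is
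$(2\lambda,\varepsilon)$-uniform given $\Pi_0$. We claim that its
string $A'$ is $(\varepsilon+6\cdot2^{-\lambda})$-uniform given
$\Pi_3$. Each of the two cases takes three applications of
Lemma~\ref{lem:step}, and ``uniform'' below means uniform up to the
error accumulated so far.

Suppose first that this member is $A_2$. Then $B_2$ is uniform given
$\Pi_1$, and in turn $D_2$ is uniform given $\Pi_2$. Apply the lemma
with seed $D_2$, $\Lambda=D_1$ and $\Lambda'=H(Y,D_1)$. It shows that
$H(Y,D_2)$ is uniform given $(X,\Pi_2,H(Y,D_1))$. Hence $A'$ is
uniform given $(X,\Pi_2)$, which determines $\Pi_3$.

Suppose next that this member is $A_1$. Then $B_1$ is uniform given
$\Pi_1$. Apply the lemma with the parties exchanged, seed $B_1$,
$\Lambda=B_2$ and $\Lambda'=D_2$. It shows that $D_1$ is uniform given
$(Y,\Pi_1,D_2)$, and hence given $(\Pi_2,D_2)$. The latter is itself a
transcript. Apply the lemma to it with seed $D_1$ and
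$\Lambda'=H(Y,D_2)$. Then $H(Y,D_1)$ is uniform given
$(X,\Pi_2,H(Y,D_2))$, so again $A'$ is uniform given $\Pi_3$.

The claim applies initially to $A_a$, and then in each of the $\log s$
rounds. Two further applications of Lemma~\ref{lem:step} treat
$(B,\tilde y)$ and $\tilde x$. The total error is at most
$(6\log s+4)2^{-\lambda}\le10s2^{-\lambda}$. Conditioning $\tilde y$
on $B$ at most doubles it.
\end{proof}

\section{Energy on a moment curve and proof of the extraction theorem}
If $B$ is a nondegenerate bilinear form on an $\F_2$-vector space with
$N$ elements, then orthogonality of characters gives
\begin{equation}\label{eq:orth}
 \Bigl|\sum_{a,b}\mu(a)\nu(b)(-1)^{B(a,b)}\Bigr|
 \le N^{1/2}\|\mu\|_2\|\nu\|_2
\end{equation}
for all real functions $\mu,\nu$. We identify $\bits^w$ with
$\F_{2^w}$, which can be constructed in deterministic polynomial time
\cite{Shoup}. We write $\Tr$ for the trace to $\F_2$.

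\begin{proposition}[Correlation with bilinear phases]\label{prop:energy}
Let $w,\rho$ be positive integers with $w\le\rho\le w^2/100$, and put
$q=2^w$. Let $K$ be the least even integer with $K\ge8\rho/w$, and put
\[
 \Phi(T)=T+T^3+\dots+T^{2K-1}.
\]
Let $(\xi,f)$ and $(\zeta,g)$ be independent random elements of
$\F_q\times\F_2^\rho$. Suppose that $\xi$ and $\zeta$ are within
$\varepsilon_1$ and $\varepsilon_2$ of uniform. Then, for every
$h\in\F_q^\times$,
\begin{equation}\label{eq:correlation}
 \bigl|\EE(-1)^{\Tr(h\Phi(\xi\zeta))+\langle f,g\rangle}\bigr|
 \le2^{-w^2/(100\rho)}+2\varepsilon_1+2\varepsilon_2.
\end{equation}
\end{proposition}
\begin{proof}
Couple $\xi$ and $\zeta$ separately to uniform variables. This keeps
the two pairs independent and changes the expectation by at most
$2\varepsilon_1+2\varepsilon_2$. We may therefore assume that $\xi$
and $\zeta$ are uniform. Note that $w\ge100$ and $K\le10\rho/w\le w$,
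so $K^4\le q$.

Put $\Gamma(\xi)=(\xi,\xi^3,\dots,\xi^{2K-1})$. Suppose that
$\sum_{i=1}^{2K}\Gamma(\xi_i)=0$. By repeated squaring,
$\sum_i\xi_i^j=0$ for all $1\le j\le2K$. The Vandermonde determinant
shows that every nonzero value occurs an even number of times among
the $\xi_i$, and hence so does $0$. Thus there are at most
$(2K-1)!!\,q^K\le K^Kq^K$ solutions. If $V$ is a sum of $K$
independent copies of $\Gamma(\xi)$, this is the energy bound
\begin{equation}\label{eq:energy}
 \sum_a\Pr(V=a)^2\le(K/q)^K.
\end{equation}

On $\F_q^K\times\F_2^\rho$ define
\[
 \chi\bigl((a,f),(b,g)\bigr)
 =(-1)^{\Tr(h\sum_ja_jb_j)+\langle f,g\rangle},
\]
which is a character in each variable. The left side of
\eqref{eq:correlation} is
$\beta=|\EE\chi((\Gamma(\xi),f),(\Gamma(\zeta),g))|$. Let $(V,f^*)$ be
a sum of $K$ independent copies of $(\Gamma(\xi),f)$. Define
$(V',g^*)$ independently in the same way from $(\Gamma(\zeta),g)$.
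Since $K$ is even, Jensen's inequality, applied to one variable and
then to the other, gives
\[
 \beta^K\le\EE\chi\bigl((V,f^*),(\Gamma(\zeta),g)\bigr),\qquad
 \beta^{K^2}\le\EE\chi\bigl((V,f^*),(V',g^*)\bigr).
\]
Split the last expectation according to the $2^\rho$ possible values
$f_0$ of $f^*$. Each piece has the form \eqref{eq:orth} on $\F_q^K$,
with
\[
 \mu(a)=\Pr(V=a,\ f^*=f_0),\qquad
 \nu(b)=\EE\bigl[\one_{V'=b}(-1)^{\langle f_0,g^*\rangle}\bigr].
\]
By \eqref{eq:energy}, $\|\mu\|_2\|\nu\|_2\le(K/q)^K$. Therefore
\[
 \beta^{K^2}\le2^\rho q^{K/2}(K/q)^K\le2^\rho q^{-K/4}\le2^{-\rho}.
\]
Since $K\le10\rho/w$, this proves \eqref{eq:correlation}.
\end{proof}

The point of this estimate is that $f$ and $g$ may be much longer than
$\xi$ and $\zeta$, and may determine them completely.

\begin{proposition}[From expansion to extraction]\label{prop:extract}
There is an absolute constant $c_0>0$ with the following property. Let
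$k\le n$ be an integer. Let $F_1,\dots,F_t:\bits^n\to\bits^m$ be
$k$-expanding, where $t$ is a power of two and $k/(16t)\le m\le k$.
For every integer $L$ with
\begin{equation}\label{eq:L}
 \log n\le L\le c_0k/t^4,
\end{equation}
there is a two-source extractor for entropy $k$ with $L$ output bits
and error at most $2^{-6L}$. It is computable in polynomial time given
the maps $F_i$.
\end{proposition}
\begin{proof}
Put
\[
 s=t^2,\quad d=11C_0L,\quad \lambda=sd+20L,\quad
 w=\lfloor k/16\rfloor,\quad \rho=tk,
\]
and let $v=O(\lambda)$ be as in Lemma~\ref{lem:merge}. We have
$\lambda\ll t^2L$. If $c_0$ is small enough, then \eqref{eq:L} gives
$s\le n\le2^L$ and
\begin{equation}\label{eq:parameters}
 40sv\le k/2,\qquad w^2/(100\rho)\ge\lambda,\qquad m/4\ge d+11L.
\end{equation}
Let $H$ be a strong seeded extractor for entropy $k$ with error
$2^{-10L}$, seed length $d$ and output length $v$.

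Let $Z_{ij}(x,y)$ consist of the first $d$ coordinates of the product
$F_i(x)F_j(y)$ in $\F_{2^m}$. Together these strings form a list
$Z(x,y)\in(\bits^d)^s$. For an arbitrary list $z=(z_1,\dots,z_s)$, run
the protocol of Lemma~\ref{lem:merge} with entropy parameter $k/2$ and
$A_a=H(x,z_a)$. It returns $\tilde x,\tilde y\in\F_{2^w}$. Put
\[
 G_z(x,y)=\Phi(\tilde x\tilde y),
\]
with $\Phi$ as in Proposition~\ref{prop:energy}. The extractor outputs
the first $L$ coordinates of $G_{Z(x,y)}(x,y)$.

Fix independent $k$-sources $X,Y$. Call a seed $\sigma$ \emph{bad for
$x$} if
\[
 \Pr\bigl(H(X,\sigma)=H(x,\sigma)\bigr)>2^{1-v}.
\]
The corresponding pairs (seed, output) have more than twice their
uniform probability. Hence $U$ is bad for $X$ with probability at most
$2^{1-10L}$. Let $\mathcal B$ be the event that every entry of
$Z(X,Y)$ is bad for $X$. We first show that
\begin{equation}\label{eq:bad}
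 \Pr(\mathcal B)\le4\cdot2^{-10L}.
\end{equation}

Let $S_i$ be the set of values taken by $F_i(X)$ with probability
greater than $2^{-3m/4}$, so that $\card{S_i}\le2^{3m/4}$. By
expansion, at most $2^{k/2}$ strings $x$ have $F_i(x)\in S_i$ for
every $i$. Their total probability is at most $2^{-k/2}$. Partition
the remaining strings into sets $\mathcal X_i$, according to the first
$i$ with $F_i(x)\notin S_i$. Define sets $\mathcal Y_j$ from $Y$ in
the same way. Write
\[
 \one_{\sigma\text{ is bad for }x}
 =\sum_{\theta\in\F_2^d}c_\theta(x)(-1)^{\langle\theta,\sigma\rangle},
 \qquad |c_\theta(x)|\le1,
\]
and substitute $\sigma=Z_{ij}(x,y)$ on
$\mathcal X_i\times\mathcal Y_j$. After taking expectations and
summing over $i,j$, the terms with $\theta=0$ contribute at most
$2^{1-10L}$. Every other term has the form \eqref{eq:orth} on
$\F_{2^m}$, with
\[
 \mu(a)=\EE\bigl[\one_{X\in\mathcal X_i,\,F_i(X)=a}\,c_\theta(X)\bigr],
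 \qquad
 \nu(b)=\Pr\bigl(Y\in\mathcal Y_j,\ F_j(Y)=b\bigr).
\]
Both functions are bounded by $2^{-3m/4}$ in absolute value and have
$\ell^1$ norm at most $1$. The term is therefore at most $2^{-m/4}$ in
absolute value. Thus
\[
 \Pr(\mathcal B)\le2^{1-k/2}+2^{1-10L}+s2^{d-m/4},
\]
and \eqref{eq:bad} follows from \eqref{eq:parameters}.

Now fix a nontrivial additive character $\psi$ of $\F_{2^w}$. For a
list $z$ and an index $a$, let $\Omega_{z,a}$ be the set of $x$ for
which $z_a$ is the first entry that is not bad. Then
\begin{equation}\label{eq:split}
 \EE\bigl[\one_{\mathcal B^c}\,\psi(G_{Z(X,Y)}(X,Y))\bigr]
 =\sum_{z,a}\EE\bigl[\one_{X\in\Omega_{z,a}}
   \one_{Z(X,Y)=z}\,\psi(G_z(X,Y))\bigr].
\end{equation}
We claim that each summand has absolute value at most
$81s2^{-\lambda}$. This is clear if
$\Pr(X\in\Omega_{z,a})<2^{-\lambda}$.

Otherwise, condition on $X\in\Omega_{z,a}$. The sources remain
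independent, $X$ is still a $(k/2)$-source, and $H(X,z_a)$ takes no
value with probability above $2^{\lambda+1-v}$. Hence
Lemma~\ref{lem:merge} applies to the protocol run with the fixed list
$z$. Let $\Pi$ be its transcript.

The list $Z(x,y)$ is an $\F_2$-bilinear function of the vectors
$(F_i(x))_i$ and $(F_j(y))_j$, each of which has $tm\le\rho$ bits.
Therefore
\[
 \one_{Z(x,y)=z}=2^{-sd}\sum_{\theta\in\F_2^{sd}}
 (-1)^{\langle\theta,z\rangle}
 (-1)^{\langle f(x),g_\theta(y)\rangle}
\]
for suitable maps $f,g_\theta$ with values in $\F_2^\rho$. Given
$\Pi$, the pairs $(\tilde x,f(X))$ and $(\tilde y,g_\theta(Y))$ are
independent. Apply Proposition~\ref{prop:energy} to them and average
over $\Pi$ and $\theta$. By Lemma~\ref{lem:merge}, each of
$\varepsilon_1,\varepsilon_2$ has average at most $20s2^{-\lambda}$.
The summand is thus at most $2^{-w^2/(100\rho)}+80s2^{-\lambda}$ in
absolute value, and the claim follows from \eqref{eq:parameters}.

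There are $s2^{sd}$ summands in \eqref{eq:split}. Together with
\eqref{eq:bad}, this gives
\[
 \bigl|\EE\,\psi(G_{Z(X,Y)}(X,Y))\bigr|
 \le4\cdot2^{-10L}+81s^22^{-20L}\le2^{-7L}.
\]
Every nontrivial Fourier coefficient of the output has this form. By
Parseval and Cauchy--Schwarz, the output is within
$2^{L/2}\cdot2^{-7L}\le2^{-6L}$ of uniform.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $k_1=\lfloor\eta k/8\rfloor$ and $L=8C(\eta/2)\ell$. If $c$ is
small enough in terms of $\eta$, then \eqref{eq:main} and
\eqref{eq:family} allow us to apply Lemma~\ref{lem:family} and
Proposition~\ref{prop:extract} with $k_1$ in place of $k$. For every
admissible tuple $\mathbf p=(p_i)$ of primes we obtain an extractor
$\Ext_{\mathbf p}$ for entropy $k_1$, with $L$ output bits and error
$2^{-6L}$.

No deterministic polynomial-time method for finding large primes is
known, so we find them from the first source. By Chebyshev's estimate,
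the proportion of primes among the integers of $[2^{m_i},2^{m_i+1})$
is at least $c_1/n$, for an absolute constant $c_1\in(0,1)$. Take a
seeded extractor $H_i$ for entropy $k_1$ with error $c_1/(2n)$, seed
length $O(\log n)$ and output length $m_i$. Given $x$, run through the
seeds $\sigma$, and let $p_i(x)$ be the first prime of the form
$2^{m_i}+H_i(x,\sigma)$. This takes polynomial time by \cite{AKS}. For
each $i$ the procedure fails for fewer than $2^{k_1}$ strings $x$,
since otherwise the uniform distribution on those strings would
contradict the choice of $H_i$.

Define $\Ext_0(x,y)=\Ext_{\mathbf p(x)}(x,y)$, with value $0$ in case
of failure. Let $X,Y$ be independent $2k_1$-sources. Failure has
probability at most $n2^{-k_1}$. The tuple $\mathbf p(X)$ takes at
most $2^{k_1/48}$ values, so the values of probability below
$2^{-k_1}$ have total probability at most $2^{-k_1/2}$. Given any
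other value, $X$ is a $k_1$-source independent of $Y$. Thus $\Ext_0$
is a deterministic polynomial-time extractor for entropy $2k_1$, with
error at most
\[
 2^{-6L}+n2^{-k_1}+2^{-k_1/2}\le2^{-5L}.
\]

It remains to lengthen the output. Let $H$ be a seeded extractor for
entropy $k$ with error $2^{-\ell-2}$, seed length $L/2$ and output
length $r=\lceil(1-\eta/2)k\rceil$. Define
\[
 \Ext(x,y)=\bigl(H(x,\sigma_1),H(y,\sigma_2)\bigr),
 \qquad\text{where }(\sigma_1,\sigma_2)=\Ext_0(x,y).
\]
Let $X,Y$ be independent $k$-sources. Fix
$\sigma=(\sigma_1,\sigma_2)\in\bits^L$. For $a,b\in\bits^r$, let
$\mathcal A_a$ be the event $H(X,\sigma_1)=a$, and let $\mathcal A'_b$
be the event $H(Y,\sigma_2)=b$. If both events have probability at
least $2^{2k_1-k}$, then the conditioned sources are independent
$2k_1$-sources, and so
\[
 \bigl|\Pr(\Ext_0(X,Y)=\sigma,\ \mathcal A_a,\ \mathcal A'_b)
 -2^{-L}\Pr(\mathcal A_a,\mathcal A'_b)\bigr|
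 \le2^{-5L}\Pr(\mathcal A_a,\mathcal A'_b).
\]
For the remaining pairs $(a,b)$, the left side is at most
$\Pr(\mathcal A_a,\mathcal A'_b)$. These probabilities sum to at most
$2^{1+r+2k_1-k}\le4\cdot2^{-\eta k/4}$.

Summing over $\sigma,a,b$ shows that $\Ext(X,Y)$ is within
\[
 2^L\bigl(2^{-5L}+4\cdot2^{-\eta k/4}\bigr)\le2^{-\ell-1}
\]
of the distribution obtained by using two independent uniform seeds,
provided that $c$ is small enough. That distribution is within
$2^{-\ell-1}$ of uniform on $2r\ge(2-\eta)k$ bits. This proves the
theorem.
\end{proof}

\section*{AI Assistance Statement}
This manuscript, including its proofs, was produced by an AI system.
It has not been independently refereed.

\end{document}
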